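# Sample-and-Hold Is Optimal: The Single-Pass Complexity of Every Lipschitz Statistic of Bounded-Degree Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Streaming algorithms for degree distributions, clustering coefficients and motif counts mostly rest on two primitives: hashing vertices, and sample-and-hold. Each new statistic has needed its own analysis, and it is usually unknown whether a different idea could use much less memory.

We settle this question for every statistic of bounded-degree graphs that changes by $O(1)$ when an edge is deleted, under additive error $\varepsilon n$ for arbitrarily small constant $\varepsilon$. If any one-pass algorithm estimates the statistic with $o(n^{1-1/(k+1)})$ bits, then sample-and-hold estimates it from $O(n^{1-1/k})$ edges. This happens exactly when the statistic is determined by the counts of connected subgraphs of *matching number* at most $k$. Hence the only space exponents are $0,\frac12,\frac23,\frac34,\dots$ and $1$. We prove the analogous classification for sketches, where vertex hashing is optimal and the *fractional* matching number gives the exponent. We also bound the advantage of quantum memory. As applications, we determine the space needed for binned clustering coefficients, their higher-order versions, and the distribution of edge triangle counts.

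## 1 Introduction

A large network is usually summarized by a few statistics, such as its degree distribution, its clustering coefficients, or the size of its best cut. When the edges arrive in a stream, we want these statistics without storing the graph.

Boldrin and Seshadhri [6] recently gave a one-pass algorithm for the binned degree-wise clustering coefficient distribution. It combines vertex hashing with sample-and-hold, and it also needs an auxiliary edge sample, because an edge can pass before its relevance is known. They ask whether edge triangle counts and higher-order clustering coefficients admit small-space algorithms too.

Behind these questions lies a general one: *which graph statistics can be estimated in one pass with a given amount of memory, and can anything beat sampling?*

*Problem definition.* The input is an $n$-vertex graph of maximum degree at most a constant $d$, whose edges arrive once, in arbitrary order. The statistic $f$ is any isomorphism-invariant function that changes by $O(1)$ when one edge is deleted. It need not be local, additive over components, or efficiently computable. We ask for the space needed to estimate $f$ within $\varepsilon n$, for every fixed $\varepsilon>0$. Section 2 gives the details.

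### 1.1 Our contributions

- **A complete classification for one pass** (Theorem 4.2). Let $k$ be the least integer such that $f$ is determined by the counts of connected subgraphs of matching number at most $k$. Then $f$ has space complexity $n^{1-1/k}$ up to a factor $O(\log n)$, attained by a sampler that does not otherwise depend on $f$. If no such $k$ exists, no exponent below $1$ suffices. In particular, every statistic estimable with $o(\sqrt n)$ bits is determined by the degree distribution and the triangle count, and needs only $O(\log n)$ bits.
- **A complete classification for sketches** (Theorem 4.3). The same statement holds with the fractional matching number, half-integer $k$, and vertex hashing.
- **A limit on quantum advantage** (Theorem 4.4). For example, if $o(n^{1/3})$ qubits suffice, then so do $O(\sqrt n\log n)$ classical bits.
- **Tight exponents for clustering statistics** (Section 6). Binned clustering coefficients and the distribution of edge triangle counts both cost $\widetilde\Theta(\sqrt n)$. Binned $q$-clique counts cost $\widetilde\Theta(n^{1-1/\lceil q/2\rceil})$. This answers both questions of [6] for bounded degree.

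## 2 Preliminaries

Fix $d\ge2$. Let $\mathcal G_n$ be the set of simple graphs with $n$ vertices and maximum degree at most $d$. Isolated vertices are allowed. Vertices carry arbitrary distinct identifiers from $[n^3]$; as in [6], they have not been renumbered consecutively. Hidden constants may depend on $d$, $k$ and the accuracy.

A *pattern* is a connected graph with at least one edge and maximum degree at most $d$, up to isomorphism. We write $|F|$ for the number of edges of $F$, and $N(F,G)$ for the number of subgraphs of $G$, not necessarily induced, that are isomorphic to $F$. Let $\nu$ and $\nu^*$ be the matching number and the fractional matching number, and define
$$\mathcal P_k=\{F:\nu(F)\le k\},\qquad \mathcal P_k^*=\{F:\nu^*(F)\le k\}.$$
Patterns in these sets have at most $2dk$ edges. The set $\mathcal P_1$ consists of the stars and the triangle.

**Definition 2.1 (Lipschitz statistic).** A *Lipschitz statistic* is an isomorphism-invariant function $f:\bigcup_n\mathcal G_n\to\mathbb R$ with $|f(G)-f(G-e)|\le1$ for every edge $e$.

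Any other Lipschitz constant can be scaled to $1$. The *distance* between two graphs in $\mathcal G_n$ is the least number of edge edits that makes them isomorphic. It bounds $|f(G)-f(H)|$, since deletions can be made first.

**Definition 2.2 (Determined statistic).** A statistic $f$ is *determined by* a finite set $\mathcal P$ of patterns if, for every $\varepsilon>0$, there is $\gamma>0$ such that for all large $n$ and all $G,H\in\mathcal G_n$,
$$\max_{P\in\mathcal P}|N(P,G)-N(P,H)|\le\gamma n\quad\Longrightarrow\quad|f(G)-f(H)|\le\varepsilon n .$$

We consider three models. In each, the algorithm knows $n$, has public randomness, and is charged only for what it stores.

- A *one-pass algorithm* keeps $s$ bits between consecutive edges.
- A *quantum one-pass algorithm* keeps $s$ qubits, applies a channel depending on each arriving edge, and measures at the end.
- A *sketch* maps edge sets to $s$-bit strings. For any partition of the edges, a decoder must answer from the strings of the parts. Linear sketches and mergeable summaries are special cases.

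An algorithm has *error* $\alpha$ if, on every input, it outputs $f(G)\pm\alpha n$ with probability at least $2/3$. We call $f$ *estimable* in space $o(g(n))$ if, for every fixed $\alpha>0$, space $o(g(n))$ suffices for error $\alpha$. We use $O(g(n))$ in the same way.

## 3 Related Work

Keeping the edges adjacent to sampled ones is a standard way to count triangles [16], and was developed into a general framework by Ahmed et al. [1]. Optimal one-pass bounds are known for triangle counting [15].

The closest work is by Kallaugher, Kapralov and Price [17]. They showed that the sketching complexity of counting *one fixed pattern* in bounded-degree graphs is governed by $\nu^*$. We use their vertex sampler, and our Lemma 5.4 adapts their parity experiment and its analysis. For streams, that lemma adapts the Boolean Hidden Hypermatching bounds [13, 27, 25]. What is new here is the passage to *all* Lipschitz statistics, and the resulting classifications.

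Li, Nguyen and Woodruff [22] showed that turnstile algorithms can be replaced by linear sketches. That equivalence fails for insertion-only graph streams [17], and even for short turnstile streams [20]. Huang and Peng [14] gave sublinear-space algorithms for several graph parameters. Monemizadeh et al. [24] simulated constant-query testers in random-order streams.

Dichotomies are known for constraint satisfaction problems. One separates polylogarithmic from $\sqrt n$ space for sketches [8]. Another separates sublinear from linear space for streams [26, 11, 2], following the Max-Cut lower bounds [21, 18]. These concern one family of objectives, for which hard instances can be drawn from a convenient random model. For an arbitrary statistic we cannot choose the graphs on which it differs. The exponential quantum advantages in [13, 19] are of the form $\operatorname{polylog} n$ versus $\sqrt n$.

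To handle arbitrary graphs we borrow ideas from the study of partition functions: Dobrushin's induction for the cluster expansion [10], its connection with local statistics [7], and complex interpolation [4]. We also use Alon's observation that local statistics can be approximated by graphs of bounded size (see [23]). Corollary 6.1 is a streaming analogue of the complexity monotonicity of Curticapean, Dell and Marx [9].

## 4 One-Pass Algorithm

Consider a copy $C$ of a pattern in the stream. Call an edge of $C$ a *source* if it arrives before every adjacent edge of $C$, and let $\sigma(C)$ be the number of sources. An algorithm that samples the sources can collect the rest of $C$ by holding adjacent edges. The sources form a matching, so $\sigma(C)\le\nu(C)$ in every order.

We state the sampler for graphs of any degree. Let $G^{(d)}$ consist of the edges that are followed by fewer than $d$ further edges at each endpoint. Then $G^{(d)}\in\mathcal G_n$, and $G^{(d)}=G$ when $G\in\mathcal G_n$.

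**Algorithm 1: $\mathtt{Hold}(k,p)$**

1. Set $h=2dk$. Maintain the stored edges in arrival order, each with a depth.
2. When an edge $e$ arrives, declare it a *seed* with probability $p$. A stored edge $e'$ of depth less than $h$ *recruits* $e$ if they share an endpoint at which fewer than $d$ stored edges follow $e'$.
3. If $e$ is a seed, store it with depth $0$. Otherwise, if it is recruited, store it with depth one more than the least depth of a recruiter.
4. At the end, call a stored edge *usable* if its depth is less than $h$ and fewer than $d$ stored edges follow it at each endpoint.
5. For each $P\in\mathcal P_k$, return $\widehat N(P)=\sum_C p^{-\sigma(C)}$. The sum is over the copies $C$ of $P$ made of usable edges whose sources are all seeds.

To estimate $f$, output $f(G')$ for any $G'\in\mathcal G_n$ whose counts agree with the estimates up to their error. Only this decoding step uses $f$.

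### 4.1 Analysis

All proofs are in the appendices.

**Proposition 4.1.** For every $\gamma>0$ there is a constant $c$ with the following property. On any graph with $n$ vertices and $m$ edges, $\mathtt{Hold}(k,cn^{-1/k})$ stores $O(mn^{-1/k})$ edges in expectation. With probability at least $0.9$, it satisfies $|\widehat N(P)-N(P,G^{(d)})|\le\gamma n$ for all $P\in\mathcal P_k$.

Our main result says that this sampler is all one ever needs.

**Theorem 4.2 (Streams).** Let $f$ be a Lipschitz statistic and let $k\ge1$ be an integer. The following are equivalent.

1. $f$ is estimable in one pass with $o(n^{1-1/(k+1)})$ bits.
2. $f$ is determined by $\mathcal P_k$.
3. $f$ is estimable by $\mathtt{Hold}$ with $O(n^{1-1/k})$ stored edges, hence $O(n^{1-1/k}\log n)$ bits.

Call the least such $k$ the *stream level* of $f$. A statistic of level $k\ge2$ is estimable with $O(n^{1-1/k}\log n)$ bits and not with $o(n^{1-1/k})$ bits. A statistic with no finite level is not estimable with $O(n^{1-\delta})$ bits for any $\delta>0$.

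**Theorem 4.3 (Sketches).** Let $f$ be a Lipschitz statistic and let $k\in\{1,\frac32,2,\frac52,\dots\}$. The following are equivalent.

1. $f$ is estimable by sketches of $o(n^{1-1/(k+1/2)})$ bits.
2. $f$ is determined by $\mathcal P^*_k$.
3. $f$ is estimable by vertex hashing (Appendix B) with $O(n^{1-1/k})$ stored edges.

Call the least such $k$ the *sketch level* of $f$. Comparing the two levels tells exactly when holding gives a polynomial saving over hashing.

**Theorem 4.4 (Quantum memory).** Let $k\ge2$ be an integer. A Lipschitz statistic that is estimable in one pass with $o(n^{1-2/(k+1)})$ qubits has stream level at most $k$.

The upper bound extends to heavy-tailed graphs when the statistic remains Lipschitz on them.

**Corollary 4.5 (Heavy tails).** Let $f$ be Lipschitz on all simple graphs, with stream level at most $k$ for every $d$. Consider any family of graphs satisfying $\sum_v(\deg v-d)_+\le\psi(d)n$ for all $d$, where $\psi(d)\to0$. On this family, $f$ is estimable with $O(n^{1-1/k})$ stored edges.

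This covers degree distributions bounded by a power law with exponent greater than $2$.

## 5 Lower Bound

We must show that a statistic with a small-space algorithm takes similar values on any two graphs with similar counts. We join the graphs by a chain of bounded length whose consecutive members the algorithm cannot tell apart.

Extend algorithms arbitrarily to illegal inputs, such as those with repeated edges. Fix a model and a space bound $s$.

**Definition 5.1 (Linked graphs).** Graphs $G,H\in\mathcal G_n$ are *$\eta$-linked* if there are two random inputs such that:

- each is, with probability at least $0.99$, a legal input whose graph is within distance $\eta n$ of $G$ and of $H$, respectively;
- every algorithm with space $s$ and a one-bit output accepts them with probabilities differing by at most $0.1$.

**Fact 5.2.** If $f$ has an algorithm with space $s$ and error $\alpha$, and $G,H$ are $\eta$-linked, then $|f(G)-f(H)|\le2(\alpha+\eta)n$.

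Otherwise, testing whether the output lies within $(\alpha+\eta)n$ of $f(G)$ would accept one input with probability at least $0.66$ and the other with probability at most $0.34$.

*First link.* The main technical step shows that one pass sees only local structure.

**Theorem 5.3 (Locality).** For all $\delta,\eta\in(0,1)$ there are $r$ and $\gamma>0$ such that the following holds for large $n$. If $G,H\in\mathcal G_n$ satisfy $|N(F,G)-N(F,H)|\le\gamma n$ for all patterns with $|F|\le r$, then they are $\eta$-linked for space $n^{1-\delta}$ in all three models.

Here $G$ and $H$ are arbitrary. For instance, one may be an expander with many short cycles and the other a union of small components.

The proof encodes each graph by a polynomial listing its subgraphs, so that the acceptance probability is a linear functional of that polynomial. We then *divide* the two polynomials. Apart from its constant term $1$, the quotient contains only large subgraphs. In a suitable order, a large subgraph has many sources, and each source shrinks its contribution by a polynomial factor.

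*Second link.* Locality lets us replace any graph by a union of small components. We then adjust one pattern count at a time.

Let $\mathcal C$ be the set of patterns with at most $L$ edges. For $z\in\mathbb R^{\mathcal C}$ define
$$N(P,z)=\sum_Fz_FN(P,F),\qquad v(z)=\sum_Fz_F|V(F)|.$$
If $z\ge0$ and $v(z)\le1$, let $G_n(z)\in\mathcal G_n$ consist of $\lfloor z_Fn\rfloor$ copies of each $F$, together with isolated vertices.

To *detach* an edge is to delete it and add an isolated edge. Let $F^S$ be $F$ with the edges of $S$ detached. For $b\in\{0,1\}$, let $u_F^b\in\mathbb R^{\mathcal C}$ be the expected vector of component counts of $F^S$, where $S$ is uniform subject to $|S|\equiv b\pmod 2$. Put $u_F=u_F^0-u_F^1$. For $|F|\ge2$ and every pattern $P$,
$$N(P,u_F)=2^{1-|F|}\,\mathbf 1[P=F].\tag{1}$$
Indeed, detaching preserves the number of edges. A copy $C\subseteq F$ of a larger pattern survives exactly when $S\cap C=\emptyset$, and $\sum_{S\subseteq F\setminus C}(-1)^{|S|}$ vanishes unless $C=F$.

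Let $\operatorname{lev}(F)$ be $\nu(F)$ for classical streams, $\nu^*(F)$ for sketches, and $\nu(F)/2$ for quantum streams.

**Lemma 5.4 (Exchange).** For all $L$, $\theta>1$ and $\kappa>0$ there are $\tau_0,c>0$ such that the following holds for every $\eta>0$ and all large $n$. Suppose that $F\in\mathcal C$ has $\operatorname{lev}(F)\ge\theta$, all coordinates of $z$ are at least $\kappa$, $v(z)\le1-\kappa$, and $|\tau|\le\tau_0$. Then $G_n(z)$ and $G_n(z+\tau u_F)$ are $\eta$-linked for space $cn^{1-1/\theta}$.

Together, the two links give a bound whose constants do not depend on $f$.

**Theorem 5.5.** Let $\mathcal P$ be a finite set of patterns, and let $\theta>1$ satisfy $\operatorname{lev}(F)\ge\theta$ for all patterns $F\notin\mathcal P$. For every $\varepsilon>0$ there are $\alpha,\gamma,c>0$ such that the following holds for large $n$. If a Lipschitz statistic $f$ has an algorithm with error $\alpha$ and space $cn^{1-1/\theta}$, then $|f(G)-f(H)|\le\varepsilon n$ whenever the $\mathcal P$-counts of $G,H\in\mathcal G_n$ differ by at most $\gamma n$.

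## 6 Application to Clustering Statistics

For a combination of pattern counts, the level is that of its hardest term.

**Corollary 6.1.** Let $f=\sum_Fc_FN(F,\cdot)$ be a finite nonzero sum over patterns. Its stream level is $\max\{\nu(F):c_F\ne0\}$, and its sketch level is $\max\{\nu^*(F):c_F\ne0\}$.

Let $K_q(v)$ be the number of $q$-cliques containing $v$. The local clustering coefficient is $\mathrm{LCC}(v)=K_3(v)/\binom{\deg v}2$, taken to be $0$ when $\deg v<2$. The level of a histogram is the largest level of its entries.

**Corollary 6.2.** For $d\ge3$, the levels are as follows.

| Statistic | Stream level | Sketch level |
|---|---|---|
| $\sum_{\deg v\in D}\mathrm{LCC}(v)$, for $\emptyset\ne D\subseteq\{2,\dots,d\}$ | $2$ | $2$ |
| $\sum_{\deg v\in D}K_q(v)$, for $3\le q\le d$ and $\emptyset\ne D\subsetneq\{q-1,\dots,d\}$ | $\lceil q/2\rceil$ | $(q+1)/2$ |
| Number of edges in exactly $j$ triangles, for $0\le j<d$ | $2$ | $2$ |
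| Histogram of the values $\mathrm{LCC}(v)$ | $\lfloor(d+1)/2\rfloor$ | $(d+1)/2$ |

The first row is the numerator of the node-averaged coefficient NDCC of [6]. The second is the numerator of the wedge-averaged coefficient WDCC when $q=3$, and of a binned higher-order coefficient [28] when $q>3$.

The denominators of NDCC and WDCC depend only on degrees, so they have level $1$. Thus, on bins holding a constant fraction of the vertices, these two distributions cost $\widetilde\Theta(\sqrt n)$ bits, although the total triangle count costs $O(\log n)$. Averaging within bins matters: the exponent for the full histogram of LCC values tends to $1$ as $d$ grows.

## 7 Conclusion

We determined, up to a logarithmic factor, which Lipschitz statistics of bounded-degree graphs can be estimated with each polynomially sublinear amount of space, by one-pass algorithms and by sketches. Sampling is optimal in both models.

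The classification concerns additive error and statistics estimable to every constant accuracy. It does not cover relative error on rare high-degree bins. It would be interesting to find the exact quantum levels, and to prove Theorem 5.3 with identifiers restricted to $[n]$.

## A Tools

Write $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and $\widehat\rho(S)=\mathbb E_x[\chi_S(x)\rho(x)]$, where $x$ is a uniform bit string. For matrices, $\|\cdot\|_1$ is the trace norm.

**Lemma A.1 (Level inequality).** Let $j\ge1$.

(a) If $\rho(x)$ is a density matrix on $s$ qubits, then $\sum_{|S|=j}\|\widehat\rho(S)\|_1^2\le(4\max(s,j)/j)^j$.

(b) If $a$ is a possibly randomized $s$-bit function of $x$, the same bound holds for $\sum_{|S|=j}\mathbb E_a\big[\mathbb E[\chi_S(x)\mid a]^2\big]$.

*Proof.* Ben-Aroya, Regev and de Wolf [5] prove that $\sum_S\delta^{|S|}\|\widehat\rho(S)\|_1^2\le4^{\delta s}$ for all $\delta\in[0,1]$. Take $\delta=j/\max(s,j)$ to get (a).

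For (b), the density $g_a$ of $x$ given $a$ has mean $1$ and is at most $1/\Pr[a]$. The Bonami–Beckner inequality gives
$$\sum_S\delta^{|S|}\widehat g_a(S)^2\le\|g_a\|_{1+\delta}^2\le\Pr[a]^{-2\delta/(1+\delta)}.$$
By concavity, the average over $a$ is at most $4^{\delta s}$. Choose $\delta$ as before. ∎

**Lemma A.2 (Finner [12]).** Let $(\xi_v)_{v\in V(F)}$ be independent, and let $h_e\ge0$ depend only on the variables at the endpoints of $e$. For every fractional matching $\omega$ of $F$, we have $\mathbb E\prod_eh_e^{\omega_e}\le\prod_e(\mathbb Eh_e)^{\omega_e}$.

**Lemma A.3 (Balinski [3]).** Every graph has a maximum fractional matching supported on vertex-disjoint edges of weight $1$ and odd cycles with edge weights $1/2$.

**Fact A.4 (Triangularity).** For any finite set of patterns, ordered by number of edges, the matrix $(N(P,F))_{P,F}$ is triangular with unit diagonal. It therefore has an integer inverse. The same holds for edge-colored patterns.

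**Lemma A.5 (Complex noise).** For each integer $K\ge2$ there is a convex open subset $U$ of the complex unit disc, containing $[0,1)$, with the following property. On every probability space, and for every $\lambda\in U$, the operator $T_\lambda=\lambda I+(1-\lambda)\mathbb E$ is a contraction of complex $L^K$.

*Proof.* For $a,u\in\mathbb C$ let
$$D(a,u)=|a+u|^K-|a|^K-K|a|^{K-2}\operatorname{Re}(\bar au).$$
The Hessian of $|z|^K$ has eigenvalues $K|z|^{K-2}$ and $K(K-1)|z|^{K-2}$. Taylor's formula, followed by homogeneity and compactness, gives
$$D(a,u)\asymp|u|^2\int_0^1(1-t)|a+tu|^{K-2}\,dt\asymp|u|^2(|a|+|u|)^{K-2},$$
with constants depending only on $K$. Hence there is $c\in(0,1)$ such that $D(a,\lambda u)\le D(a,u)$ whenever $|\lambda|\le c$.

Apply this with $a=\mathbb Eg$ and $u=g-\mathbb Eg$, and take expectations. The linear terms vanish, so $\|T_\lambda g\|_K\le\|g\|_K$ for $|\lambda|\le c$. Finally, $T_1=I$ and $T_\lambda$ is affine in $\lambda$. We can take $U$ to be the interior of the convex hull of this disc and the point $1$. ∎

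## B Additional Algorithms

The following is the vertex sampler of [17].

**Algorithm 2: $\mathtt{Hash}(P,p)$**

1. Choose a fractional vertex cover $y:V(P)\to[0,1]$ of total weight $\nu^*(P)$. It exists by LP duality.
2. Using public randomness, give each identifier an independent uniform *role* $u\in V(P)$, and make it *active* with probability $p^{y_u}$.
3. Keep an edge if its endpoints are active and their roles are adjacent in $P$.
4. Count the embeddings of $P$ that send each $u$ to an active vertex of role $u$. Divide by $\pi\,|\mathrm{Aut}(P)|$, where $\pi=|V(P)|^{-|V(P)|}p^{\nu^*(P)}$.

Each edge is kept with probability at most $p$, by a rule that depends only on that edge. So the list of kept edges is a sketch.

Each embedding is counted with probability $\pi$, so the estimate is unbiased. Vertex-disjoint embeddings are counted independently, and only $O(n)$ pairs of embeddings intersect. For $P\in\mathcal P_k^*$ and $p=cn^{-1/k}$, the variance is therefore $O(n/\pi)=O(n^2/c^k)$. For large $c$, Chebyshev's inequality gives all counts in $\mathcal P^*_k$ within $\gamma n$ with probability at least $0.9$. The expected number of kept edges is $O(n^{1-1/k})$.

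## C Additional Proofs

### C.1 Proof of Proposition 4.1

A stored edge recruits at most $2d$ edges. Each seed therefore accounts for at most $(2d)^{h+1}$ stored edges, which gives the space bound.

A stored edge of depth less than $h$ causes the next $d$ edges at each endpoint to be stored. It is therefore usable exactly when it lies in $G^{(d)}$.

Let $C\subseteq G^{(d)}$ be a copy of $P$ whose sources are all seeds. By induction along the stream, the $i$-th edge of $C$ is stored with depth at most $i-1<h$. Hence
$$\widehat N(P)=\sum_{C\subseteq G^{(d)},\ C\cong P}p^{-\sigma(C)}\,\mathbf 1[\text{all sources of $C$ are seeds}].$$
Each term has mean $1$ and second moment at most $p^{-k}$. Edge-disjoint copies give independent terms, and only $O(n)$ pairs of copies share an edge. The variance is thus $O(np^{-k})=O(n^2/c^k)$. Chebyshev's inequality and a union bound over $\mathcal P_k$ finish the proof. ∎

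### C.2 Proof of Theorem 5.3

A *colored graph* has maximum degree at most $d$ and a proper edge coloring by $[K]$, where $K\ge2$ is a constant. Isomorphisms preserve colors. We identify an edge set with the graph it spans.

A *$K$-stage protocol* has a register of $s$ qubits. At stage $t$ it applies a channel depending on a multiset $y_t$ of pairs of identifiers. A final measurement accepts or rejects.

Once the public randomness is fixed, all three models give such protocols. A streaming algorithm reads $y_1,\dots,y_K$ in turn, each in lexicographic order. For a sketch, stage $t$ appends the string of $y_t$ to the register. So it suffices to treat protocols with $s\le Kn^{1-\delta}$.

Fix constants $\lambda_0\in(0,1)$ and $\mu>0$, and let $M=\lfloor\mu n\rfloor$. For a colored graph $X$, generate the random input $I(X)$ as follows.

1. Detach each edge independently with probability $1-\lambda_0$, keeping its color.
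2. Add $M$ isolated edges of each color.
3. Give all vertices independent uniform identifiers, and let $y_t$ list the edges of color $t$.

We first treat graphs whose small counts agree exactly.

**Lemma C.1.** There is $r_0=r_0(d,K,\delta)$ with the following property. Let $X,Y$ be colored graphs on at most $n$ vertices, with equally many copies of every connected colored graph having between $1$ and $r_0$ edges. Then the acceptance probabilities on $I(X)$ and $I(Y)$ differ by $o(1)$, uniformly over $X$, $Y$ and the protocol.

The proof uses three lemmas, in which $X$ and $Y$ satisfy this hypothesis.

*Subgraph polynomials.* Introduce a commuting variable $w_C$ of degree $|C|$ for each isomorphism type of connected colored graph with an edge. For an edge set $B$, let $w_B$ be the product of the variables of its components. Every monomial has this form. Define
$$Z_X=\sum_{B\subseteq E(X)}w_B .$$
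For a formal power series $Q=\sum_Bq_Bw_B$, put
$$\|Q\|_\zeta=\sum_B|q_B|\zeta^{|B|},\qquad Q(\lambda)=\sum_Bq_B\lambda^{|B|}w_B .$$
This norm is submultiplicative. Since $Z_X$ has constant term $1$, it has a formal inverse and a formal logarithm.

**Lemma C.2.** Let $\zeta_0=1/(12d^24^d)$. For $0<\zeta\le\zeta_0$,
$$\|Z_Y/Z_X-1\|_\zeta\le\exp\big(dn(\zeta/\zeta_0)^{r_0}\big)-1 .$$

*Proof.* We first show, by induction on $|A|$, that
$$\|Z_A/Z_{A-e}-1\|_{\zeta_0}\le1/2$$
for every colored graph $A$ and every $e\in A$. Classifying subgraphs by the component containing $e$ gives
$$Z_A=Z_{A-e}+\sum_{C\ni e\ \text{connected}}w_C\,Z_{A\setminus\Gamma(C)},$$
where $\Gamma(C)$ is the set of edges with an endpoint in $C$.

The ratio $Z_{A\setminus\Gamma(C)}/Z_{A-e}$ is a product of at most $2d|C|$ ratios $Z_{A'-e'}/Z_{A'}$ with $|A'|<|A|$. By induction, each has norm at most $2$. At most $(2d)^{2\ell}$ connected sets of $\ell$ edges contain $e$, as one sees by walking around a spanning tree in the line graph. The norm in question is therefore at most
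$$\sum_{\ell\ge1}(4d^24^d\zeta_0)^\ell=\sum_{\ell\ge1}3^{-\ell}=1/2 .$$

Telescoping gives $\|\log Z_X\|_{\zeta_0}\le|X|\ln2\le dn/2$, and likewise for $Y$.

Next, $Z_X$ and $Z_Y$ agree in all degrees up to $r_0$. To see this, let $B=B'\sqcup C$ with $C$ connected, and classify pairs of copies of $B'$ and $C$ by their union. This writes $N(B',X)N(C,X)$ as a positive multiple of $N(B,X)$ plus a combination of counts of graphs with fewer components and at most $|B|$ edges. The coefficients do not depend on $X$. Induction on the number of components gives $N(B,X)=N(B,Y)$ for $|B|\le r_0$.

Thus $\log Z_Y-\log Z_X$ has no terms of degree at most $r_0$, and its $\zeta$-norm is at most $dn(\zeta/\zeta_0)^{r_0}$. Exponentiating proves the lemma. ∎

*The protocol as a functional.* Let $m_t$ be the number of edges of color $t$ in $X$. It is the same in $Y$.

Let $A$ be a colored graph with at most $m_t+M$ edges of each color $t$. Fill it up with isolated edges until it has exactly $m_t+M$ of each color, and assign independent uniform identifiers. Write $\operatorname{acc}(A)$ for the resulting acceptance probability. On monomials obeying these edge bounds, define
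$$\Lambda(w_B)=\sum_{A\subseteq B}(-1)^{|B\setminus A|}\operatorname{acc}(A),$$
and extend linearly. For $|B|\le M$ and $\lambda\in\mathbb C$, the binomial theorem gives
$$\Lambda(Z_X(\lambda)w_B)=\sum_{A\subseteq X}\lambda^{|A|}(1-\lambda)^{|X\setminus A|}\sum_{A'\subseteq B}(-1)^{|B\setminus A'|}\operatorname{acc}(A\sqcup A').\tag{2}$$
In particular, $\Lambda(Z_X(\lambda_0))$ is the acceptance probability on $I(X)$. The same statements hold for $Y$.

Set
$$J=\lceil n^{1-\delta/2}\rceil,\qquad\beta=(8J/M)^{1/2},\qquad\zeta=2\beta^{1/(2d)^K}.$$
For large $n$ we have $s\le J\le M/8$.

**Lemma C.3.** If $|B|\le J$, then $|\Lambda(Z_X(\lambda_0)w_B)|\le\zeta^{|B|}$.

*Proof.* Call an edge of $B$ a *source* if its color is smaller than the colors of all adjacent edges. The sources form a matching. Let $\sigma_t$ of them have color $t$, and put $\sigma=\sum_t\sigma_t$. Every edge reaches a source in at most $K-1$ steps by following decreasing colors. Hence $\sigma\ge|B|/(2d)^K$.

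At $\lambda_0$, the outer sum in (2) is an average. Fix $A$ and all pairs coming from $X$, detached or not. Also fix which non-source edges belong to $A'$; there are $2^{|B|-\sigma}$ choices. It suffices to bound the remaining signed sum over sets of sources by $2^\sigma\beta^\sigma$.

Let $B$ have $j_t$ edges of color $t$. We generate its $\sigma_t$ sources of that color, together with the $M-j_t$ remaining isolated edges, from $M-j_t+\sigma_t\ge M/2$ *slots*. Slot $i$ has two independent uniform pairs $p_i^0,p_i^1$ and a uniform bit $x_i$, and it contributes $p_i^{x_i}$ to $y_t$.

A uniformly random injection $\iota_t$, with image $S_t$, assigns the sources of color $t$ to slots. The endpoints in $B$ of the source in slot $i$ receive the identifiers $p_i^0$. All other vertices receive independent identifiers. That source is then attached if $x_i=0$ and detached if $x_i=1$. Writing $x^t$ for the bits of color $t$, the signed sum equals
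$$2^\sigma\,\mathbb E\Big[\mathbf 1[\text{accept}]\prod_t\chi_{S_t}(x^t)\Big].$$

Condition on everything except the bits and the injections. An edge of color $t$ can be adjacent only to sources of smaller color. So the stage-$t$ channel $\Phi_t$ depends only on $x^t$ and $\iota_1,\dots,\iota_{t-1}$. Let $W_0$ be the initial state, and define
$$W_t=\mathbb E_{x^t}\big[\chi_{S_t}(x^t)\,\Phi_t(W_{t-1})\big].$$
The expectation above is at most $\mathbb E\|W_K\|_1$ in absolute value.

Given the earlier injections, $W_{t-1}$ is a fixed Hermitian matrix and $S_t$ is a uniform set of $\sigma_t$ slots. If $\sigma_t\ge1$, there are at least $(M/(2\sigma_t))^{\sigma_t}$ such sets. Apply Lemma A.1(a) to the images under $\Phi_t$ of the normalized positive and negative parts of $W_{t-1}$. With Cauchy–Schwarz, this gives
$$\mathbb E_{\iota_t}\|W_t\|_1\le\beta^{\sigma_t}\|W_{t-1}\|_1 .$$
The same bound holds when $\sigma_t=0$, because channels contract the trace norm. Hence $\mathbb E\|W_K\|_1\le\beta^\sigma$. ∎

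To discard terms of degree above $J$, we need a cruder bound that holds for complex $\lambda$.

**Lemma C.4.** Let $U$ be as in Lemma A.5. If $\lambda\in U$ and $|B|\le J$, then
$$|\Lambda(Z_X(\lambda)w_B)|\le4^{(K+1)s}\zeta^{|B|}.$$
The same holds for $Y$.

*Proof.* Expand the initial state, the channels and the measurement in the basis of matrix units. All entries have modulus at most $1$. The acceptance probability thus becomes a sum of at most $4^{(K+1)s}$ products $\prod_t\phi_t(y_t)$. Each $\phi_t$ is a symmetric function of $m_t+M$ pairs, with $|\phi_t|\le1$.

Fix one product, and let $\mathbb E_i$ average coordinate $i$ over a uniform pair. Obtain $\psi_t$ from $\phi_t$ by applying $I-\mathbb E_i$ to the $j_t$ coordinates belonging to $B$, and $\mathbb E_i$ to the $M-j_t$ coordinates belonging to neither $X$ nor $B$. By (2), this product contributes
$$\mathbb E\prod_tT_\lambda^{\otimes m_t}\psi_t .$$
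Here $T_\lambda$ acts on the coordinates belonging to $X$, and the expectation is over the identifiers of $X\sqcup B$.

Each color class is a matching, so the arguments of any one factor are independent uniform pairs. Hölder's inequality and Lemma A.5, applied one coordinate at a time, bound the contribution by $\prod_t\|\psi_t\|_K$.

Clearly $\|\psi_t\|_\infty\le2^{j_t}$. The $\binom M{j_t}$ ways to choose $j_t$ of the $M$ coordinates outside $X$ give projections of $\phi_t$ onto mutually orthogonal subspaces. By symmetry they all have the norm of $\psi_t$. Therefore
$$\|\psi_t\|_2^2\le\binom M{j_t}^{-1}\le(J/M)^{j_t}.$$
Combining the two bounds gives $\|\psi_t\|_K\le\big(2(J/M)^{1/K}\big)^{j_t}\le\zeta^{j_t}$. Multiply over $t$ and sum over the products. ∎

*Proof of Lemma C.1.* Let $Q=Z_Y/Z_X$. Since $\zeta=O(n^{-\delta/(4(2d)^K)})$, Lemma C.2 gives $\|Q-1\|_\zeta=o(1)$ for any fixed $r_0>4(2d)^K/\delta$.

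Let $Q_J$ be the part of $Q$ of degree at most $J$, and consider the polynomial
$$R(\lambda)=\Lambda\big(Z_Y(\lambda)-Z_X(\lambda)Q_J(\lambda)\big).$$
It has a zero of order greater than $J$ at the origin. By Lemma C.4, $|R|\le3\cdot4^{(K+1)s}$ on $U$.

Let $\varphi$ map $U$ conformally onto the unit disc, with $\varphi(0)=0$. The Schwarz lemma gives
$$|R(\lambda_0)|\le3\cdot4^{(K+1)s}|\varphi(\lambda_0)|^J=o(1),$$
because $|\varphi(\lambda_0)|<1$ is a constant and $s=o(J)$. Finally, Lemma C.3 gives
$$|\Lambda(Z_Y(\lambda_0))-\Lambda(Z_X(\lambda_0))|\le|R(\lambda_0)|+\|Q_J-1\|_\zeta=o(1).\qquad∎$$

*Proof of Theorem 5.3.* Set
$$\kappa=\frac{\eta}{3d},\qquad K=\lceil2d/\kappa\rceil,\qquad\lambda_0=1-\frac{\kappa}{16d},\qquad\mu=\frac{\kappa}{16K}.$$
Take $r_0$ from Lemma C.1, and let $r=2dr_0$.

Color the edges of $G$ independently and uniformly from $[K]$. Delete every edge that has the same color as an adjacent edge. Then select each vertex with probability $\kappa$ and delete its edges. With probability $1-o(1)$, at most $2\kappa dn$ edges are deleted and at least $\kappa n/2$ vertices are isolated.

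Consider a connected subgraph $C\subseteq G$ with at most $r_0$ edges, and a prescribed proper coloring of it. The probability that $C$ receives this coloring and survives is
$$K^{-|C|}(1-\kappa)^{|V(C)|}\prod_{e\in\Gamma(C)\setminus C}\big(1-c(e)/K\big),$$
where $c(e)$ is the number of distinct colors on edges of $C$ adjacent to $e$. Expand the product and sum over $C$. The expected count of each connected colored graph with at most $r_0$ edges is then a fixed linear combination of the numbers $N(F,G)$ with $|F|\le r$. By bounded degree, each count has variance $O(n)$.

The same holds for $H$. We can therefore fix colored subgraphs of $G$ and $H$ that satisfy the two bounds above and whose connected counts up to $r_0$ edges differ by $O(\gamma n)+o(n)$.

By Fact A.4, the vector of differences is an integer combination of the count vectors of connected colored graphs with at most $r_0$ edges. The coefficients are $O(\gamma n)+o(n)$. Add these graphs as new components to one side or the other, according to the signs. For small $\gamma$, this uses at most $\kappa n/8$ isolated vertices on each side. The resulting graphs $X$ and $Y$ satisfy the hypothesis of Lemma C.1.

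With probability $1-o(1)$, forming $I(X)$ detaches at most $\kappa n/16$ edges and gives distinct identifiers. It also adds at most $\kappa n/16$ isolated edges. The remaining isolated vertices accommodate all these edges. So $I(X)$ is legal, and its graph is within distance $3\kappa dn=\eta n$ of $G$. The same holds for $I(Y)$ and $H$. ∎

### C.3 Proof of Lemma 5.4

The experiment and the case distinction for sketches follow [17]. Assume $\tau\ge0$; otherwise exchange the two parities. Let
$$\mu=\kappa/L,\qquad M=\lfloor\mu n\rfloor,\qquad T=\lfloor\tau n\rfloor,$$
and require $\tau_0\le\mu/8$. Let $\mathbf e$ be the unit vector of the one-edge pattern. Then
$$z'=z-\tau u_F^1-(\mu-\tau)|F|\,\mathbf e$$
is nonnegative.

*The experiment.* Take $T$ copies of $F$. Give each edge $e$ of $F$ its own $M$ slots and a uniformly random injection $\iota_e:[T]\to[M]$. Each slot has two candidate pairs $p^0,p^1$ and a bit $x$, and contributes $p^x$ to the input. In slot $\iota_e(i)$, the candidate $p^0$ is the pair of identifiers of $e$ in copy $i$. The input also contains the edges of a background graph $G_n(z')$. The identifiers of the copies, of all other candidates, and of the background are independent and uniform.

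In the *reference experiment*, all bits are uniform. In *experiment $b$*, they are conditioned so that the $|F|$ bits of each copy sum to $b$ modulo $2$. Each copy then appears as $F^S$, for an independent uniform $S$ of parity $b$.

With probability $1-o(1)$, the identifiers are distinct, and the component counts are $nz+o(n)$ in experiment $1$ and $n(z+\tau u_F)+o(n)$ in experiment $0$. Moreover,
$$v(z+\tau u_F)\le1-\kappa+2L\tau\le1-\kappa/2 .$$
So the first condition of Definition 5.1 holds, uniformly in $z$ and $\tau$.

Let $x_e$ be the string of bits in the slots of $e$. Relative to the reference experiment, experiment $b$ has density
$$\sum_{R\subseteq[T]}(-1)^{b|R|}\prod_{e\in F}\chi_{\iota_e(R)}(x_e).\tag{3}$$
Put
$$\beta_q=\frac{4\max(s,q)}M\le1,\qquad\Delta=\sum_{q=1}^T\binom Tq\beta_q^{\theta q}.$$
Considering $q\le s$ and $q>s$ separately, the $q$-th term is at most
$$\max\big(3T(4s/M)^\theta,\ 12T/M\big)^q .$$
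Hence $\Delta\le0.01$ for sufficiently small $\tau_0$ and $c$.

We show that the output in each experiment is within $L^1$ distance $\max(\Delta,\sqrt\Delta)\le0.1$ of the reference output. The two acceptance probabilities then differ by at most $0.1$. Fix the public randomness, and give an observer all injections, all candidates and the background.

*Streams.* Let $t=\nu(F)\ge2$, and stream the slots of a maximum matching of $F$ first. Their candidates are independent of the injections, because these $t$ edges are vertex-disjoint. Fix those candidates. The memory after this prefix is a function $\rho(x)$ of its $tM$ bits. Give the observer this memory and all remaining bits $x'$, so that it can finish the run.

Let $S_R$ be the union of the sets $\iota_e(R)$ over the matching. Let $\chi'_R(x')$ be the product of the other characters in (3). The observer's state differs from the reference by
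$$\mathbb E_{x'}\Big\|\sum_{R\ne\emptyset}(-1)^{b|R|}\chi'_R(x')\,\widehat\rho(S_R)\Big\|_1 .\tag{4}$$
For $|R|=q$, the set $S_R$ is uniform among $\binom Mq^t\ge(M/q)^{tq}$ sets of size $tq$. Lemma A.1 thus gives $\mathbb E\|\widehat\rho(S_R)\|_1^2\le\beta_q^{tq}$. In the quantum case $t/2\ge\theta$, so the triangle inequality bounds the mean of (4) by $\Delta$.

In the classical case, $\widehat\rho(S)$ is diagonal with entries $\Pr[a]\,\mathbb E[\chi_S\mid a]$, where $a$ is the memory. Since $F$ is connected, it has an edge outside the matching, so the characters $\chi'_R$ are distinct. Cauchy–Schwarz, orthogonality and Lemma A.1(b) bound the mean of (4) by
$$\Big(\sum_{q\ge1}\binom Tq\beta_q^{tq}\Big)^{1/2}\le\sqrt\Delta .$$

*Sketches.* Use one part for the slots of each edge of $F$, and one for the background. Give the observer all the strings. In the reference experiment, let $g_{e,R}$ be the conditional mean of $\chi_{\iota_e(R)}(x_e)$ given the candidates, injection and string of $e$. By (3), the likelihood ratio of the observer's view is
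$$1+\sum_{R\ne\emptyset}(-1)^{b|R|}\prod_eg_{e,R}.$$

Let $\xi_v$ be the vector of identifiers of the $T$ copies of $v$. Given $\xi$, the variables $g_{e,R}$ are independent over $e$. The function $h_e=\mathbb E[g_{e,R}^2\mid\xi]$ lies in $[0,1]$ and depends only on the endpoints of $e$. The candidates of $e$ are independent of $\iota_e$, so Lemma A.1(b) gives $\mathbb Eh_e\le\beta_q^q$, where $q=|R|$.

Take $\omega$ from Lemma A.3. By Lemma A.2,
$$\mathbb E\prod_eh_e^{\omega_e}\le\beta_q^{q\nu^*(F)}\le\beta_q^{\theta q}.$$

If $\omega$ has full support, then $F$ is an odd cycle and all weights are $1/2$. In that case $\mathbb E\prod_e|g_{e,R}|\le\mathbb E\prod_eh_e^{1/2}$, and the $L^1$ distance is at most $\Delta$.

Otherwise, choose $e_0$ with $\omega_{e_0}=0$, and also reveal $x_{e_0}$. This replaces $g_{e_0,R}$ by $\chi_{\iota_{e_0}(R)}(x_{e_0})$ and makes the terms orthogonal. Their second moments are
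$$\mathbb E\prod_{e\ne e_0}h_e\le\mathbb E\prod_eh_e^{\omega_e},$$
so the $L^1$ distance is at most $\sqrt\Delta$. ∎

### C.4 Proof of Theorem 5.5

Assume $\varepsilon<1$. Apply Theorem 5.3 with $\delta=1/\theta$ and $\eta=\varepsilon/8$, obtaining $r$ and $\gamma_0$. Increase $r$ so that every pattern in $\mathcal P$ has at most $r$ edges. Constants in $O(\gamma)$ below depend only on $d$, $r$ and $\mathcal P$.

*Passing to small components.* The vectors $(N(F,G)/|V(G)|)_{|F|\le r}$, over all graphs of maximum degree at most $d$, form a bounded set. Finitely many of them therefore form a $\gamma$-net in the maximum norm. Let $L\ge r$ bound the number of edges of the corresponding graphs, and define $\mathcal C$ with this $L$.

Counting components in the net graphs closest to $G$ and $H$ gives nonnegative vectors $a,b\in\mathbb R^{\mathcal C}$ with $v(a),v(b)\le1$. Their counts up to $r$ edges are within $\gamma$ of $N(F,G)/n$ and $N(F,H)/n$, respectively. We modify them in three steps.

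1. Their $\mathcal P$-counts differ by at most $3\gamma$. By Fact A.4, adding nonnegative vectors supported on $\mathcal P$, with entries $O(\gamma)$, makes these counts equal.
2. Add to both the vector with equal coordinates and $v$-value $\gamma$.
3. Multiply both by the same factor $1-O(\gamma)$, so that $v(a),v(b)\le1-\gamma$.

For $z\ge0$ and $|F|\le r$ we have $N(F,z)=O(v(z))$. So these steps change the counts up to $r$ edges by $O(\gamma)$. Fix $\gamma$ small enough that the total error is at most $\gamma_0/2$. By Theorem 5.3, $G$ is $\eta$-linked to $G_n(a)$, and $H$ is $\eta$-linked to $G_n(b)$.

There is also $\kappa>0$, depending only on $d$, $\gamma$ and $L$, such that all coordinates of $a$ and $b$ are at least $2\kappa$ and $v(a),v(b)\le1-2\kappa$.

*Moving from $a$ to $b$.* Patterns outside $\mathcal P$ have at least two edges, because $\theta>1$. By (1) and Fact A.4,
$$b-a=\sum_{F\in\mathcal C\setminus\mathcal P}c_Fu_F,\qquad c_F=2^{|F|-1}N(F,b-a).$$
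The coefficients are bounded in terms of $d$ and $L$.

Perform $\ell$ rounds, each of which adds the vectors $c_Fu_F/\ell$ one at a time. Every intermediate point is within $O_{d,L}(1/\ell)$ of the segment from $a$ to $b$. For a sufficiently large constant $\ell$, independent of $G$ and $H$, Lemma 5.4 applies to every step. Let $c\le1$ be a constant given by that lemma.

There are at most $W=\ell|\mathcal C|$ steps. Set $\alpha=\varepsilon/(8(W+1))$. For large $n$, each step joins two $\alpha$-linked graphs. Summing Fact 5.2 along the chain gives
$$|f(G)-f(H)|\le4(\alpha+\eta)n+4W\alpha n=\varepsilon n .\qquad∎$$

### C.5 Proofs of Theorems 4.2–4.4 and Corollary 4.5

Apply Theorem 5.5 with the following parameters.

- For classical streams, take $\mathcal P=\mathcal P_k$ and $\theta=k+1$.
- For sketches, take $\mathcal P=\mathcal P_k^*$ and $\theta=k+\frac12$. This is valid because $\nu^*$ is half-integral, by Lemma A.3.
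- For quantum streams, take $\mathcal P=\mathcal P_k$ and $\theta=(k+1)/2$.

This proves Theorem 4.4, and shows that item 1 implies item 2 in Theorems 4.2 and 4.3.

Now assume item 2, and take $\gamma$ from Definition 2.2. Estimate the counts within $\gamma n/2$, using Proposition 4.1 or Appendix B. Abort if the sample exceeds ten times the bound on its expected size. Output $f(G')$ for any $G'\in\mathcal G_n$ whose counts are within $\gamma n/2$ of the estimates. With probability at least $0.8$, such a graph exists and the output is within $\varepsilon n$ of $f(G)$. This proves item 3, which clearly implies item 1.

For Corollary 4.5, the graph $G^{(d)}$ omits at most $\sum_v(\deg v-d)_+\le\psi(d)n$ edges. Choose $d$ with $\psi(d)\le\varepsilon/2$, and estimate $f(G^{(d)})$ within $\varepsilon n/2$ as above. Since $m=O(n)$, Proposition 4.1 gives the space bound. ∎

### C.6 Proofs of Corollaries 6.1 and 6.2

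*Corollary 6.1.* The sum is Lipschitz after scaling, and it is determined by the patterns in its support. Conversely, suppose $c_F\ne0$ and $|F|\ge2$. Take $\Theta(n)$ copies of the disjoint union of all $F^S$ with $|S|$ even. Compare this with the same number of copies for $|S|$ odd. By (1), the two graphs agree on every pattern count except that of $F$, and their values of $f$ differ by $\Theta(n)$. So every set that determines $f$ contains $F$. ∎

*Corollary 6.2, first two rows.* Both statistics have the form $\sum_v\phi(\deg v)K_q(v)$, where $\phi$ is nonconstant on $\{q-1,\dots,d\}$ and $q=3$ in the first row. On that range, write
$$\phi(x)=\sum_{i=0}^{d-q+1}a_i\binom{x-q+1}i .$$
Some $a_i$ with $i\ge1$ is nonzero. For $i\ge1$, the $i$-th term counts the $q$-clique with $i$ pendant edges at one vertex. This pattern has $\nu=\lceil q/2\rceil$ and $\nu^*=(q+1)/2$. The term $i=0$ counts the clique itself, whose values are no larger.

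*Third row.* Let $t_e$ be the number of triangles containing $e$. Then
$$\mathbf 1[t_e=j]=\sum_{i=j}^{d-1}(-1)^{i-j}\binom ij\binom{t_e}i .$$
For $i\ge2$, the sum $\sum_e\binom{t_e}i$ counts the pattern of $i$ triangles on a common edge, which has $\nu=\nu^*=2$. The term $i=d-1\ge2$ has a nonzero coefficient. Terms with $i\le1$ count edges and triangles.

*Last row.* Each histogram entry is a sum over $v$ of a function of the graph induced on the neighbors of $v$. By Möbius inversion, that function is a combination of subgraph counts of the neighborhood. Adding $v$ back shows that the entry is a multiple of $n$ plus a combination of patterns on at most $d+1$ vertices. This gives the upper bounds on both levels.

For the entry $\mathrm{LCC}=0$, apply inclusion–exclusion to the triangles at $v$. A set of these triangles has the $(d+1)$-clique as its union only if it contains all $\binom d2$ of them. So this clique has coefficient $\pm(d+1)\ne0$. Its matching number is $\lfloor(d+1)/2\rfloor$ and its fractional matching number is $(d+1)/2$. ∎
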